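\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\eu}{\mathrm{e}}

\title{Local Cuts and the Cofilling Profile of the Simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gromov's cofilling profile $\varphi_d(\alpha)$ is the least density of the coboundary of a minimal $d$-uniform hypergraph of density at least $\alpha$. Matou\v{s}ek and Wagner conjectured a formula for it. We prove their conjecture for graphs: $\varphi_2(\alpha)=\frac34\alpha(1+\sqrt{1-4\alpha})$ for all $\alpha\le 2/9$. We also prove its asymptotic form $\varphi_d(\alpha)=\frac{d+1}{d}\alpha-O_d(\alpha^2)$ for every $d$, which was known for $d\le3$. As a consequence, the constant $c_d$ in B\'ar\'any's first selection lemma is at least $1/(1000\,d!)$, which improves Gromov's bound by a factor of order $d$, and $c_3>0.08$.
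\end{abstract}

\section{Introduction}
If no cut of a graph has edge density above $1/2$, how many triples of vertices must span an odd number of edges? This question and its hypergraph version come from Gromov's work~\cite{Gromov} on points covered by many simplices.

Let $V$ be a set of $n$ vertices. A \emph{$d$-graph} is a family $E\subseteq\binom Vd$ of \emph{edges}, and its density is $\|E\|=|E|/\binom nd$. Its \emph{coboundary} $\delta E$ consists of the $(d+1)$-sets which contain an odd number of edges. We write $+$ for symmetric difference and call $E$ \emph{minimal} if $|E+\delta S|\ge|E|$ for every $(d-1)$-graph $S$. Equivalently,
\begin{equation}\label{eq:min}
|E\cap\delta S|\le \tfrac12|\delta S|\qquad\text{for every $(d-1)$-graph $S$.}
\end{equation}
For $d=2$ the family $\delta S$ is the set of pairs between $S$ and $V\setminus S$, so we call $\delta S$ a \emph{cut} for every $d$. The \emph{cofilling profile} is the nondecreasing function
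\[
\varphi_d(\alpha)=\liminf_{n\to\infty}\ \min\Big\{\|\delta E\| : E\subseteq\tbinom Vd \text{ minimal},\ \|E\|\ge\alpha\Big\}.
\]
For example, $\varphi_1(\alpha)=2\alpha(1-\alpha)$ for $\alpha\le1/2$.

Matou\v{s}ek and Wagner~\cite{MW} gave the following upper bound. Let $0<\xi\le 1/(d+1)$, and split $V$ into a class $V_0$ of size $\xi n$ and classes $V_1,\dots,V_d$ of size $(1-\xi)n/d$. Let $E$ be the complete $d$-partite $d$-graph on $V_0,\dots,V_{d-1}$. Then $E$ is minimal, and $\delta E$ is complete $(d+1)$-partite on $V_0,\dots,V_d$. They conjectured that this construction is optimal.

\begin{conjecture}[Matou\v{s}ek, Wagner~\cite{MW}]\label{conj:main}
If $0<\xi\le\frac1{d+1}$ and $\alpha=d!\,\xi\big(\frac{1-\xi}{d}\big)^{d-1}$, then
\[
\varphi_d(\alpha)=\frac{d+1}{d}\,\alpha\,(1-\xi).
\]
\end{conjecture}

They singled out the case $d=2$, and also the weaker statement that $\varphi_d(\alpha)=\frac{d+1}{d}\alpha-o(\alpha)$ as $\alpha\to0$ for each fixed $d$.

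A short averaging argument~\cite{Gromov,LM,MeWa} gives a first lower bound. For a vertex $w$, let $\lk_wE=\{\tau\setminus\{w\}: w\in\tau\in E\}$. Then $E+\delta(\lk_wE)=\lk_w(\delta E)$, so $|\lk_w(\delta E)|\ge|E|$ if $E$ is minimal. Summing over $w$ gives $(d+1)|\delta E|\ge n|E|$, and hence
\begin{equation}\label{eq:basic}
\|\delta E\|\ge\|E\|,\qquad \varphi_d(\alpha)\ge\alpha .
\end{equation}
Matou\v{s}ek and Wagner improved this for small $\alpha$ when $d\in\{2,3\}$. They proved $\varphi_2(\alpha)\ge\frac32\alpha-O(\alpha^2)$ and $\varphi_3(\alpha)\ge\frac43\alpha-O(\alpha^2)$. The best bound for graphs that we know of was obtained with flag algebras.

\begin{theorem}[Kr\'al', Mach, Sereni~\cite{KMS}]
For $\alpha\le 2/9$ we have $\varphi_2(\alpha)\ge\frac34\alpha\big(3-\sqrt{8\alpha+1}\big)$.
\end{theorem}

This meets the conjectured value only at the two ends of the interval. We prove Conjecture~\ref{conj:main} for $d=2$, and its asymptotic form for every $d$.

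\begin{theorem}\label{thm:main}
The cofilling profiles satisfy
\begin{itemize}
\item[(a)] $\varphi_2(\alpha)=\frac34\alpha\big(1+\sqrt{1-4\alpha}\big)$ for $0<\alpha\le\frac29$,
\item[(b)] $\varphi_d(\alpha)=\frac{d+1}{d}\alpha-\Theta_d(\alpha^2)$ as $\alpha\to0$, for every $d\ge1$,
\item[(c)] $\varphi_d(\alpha)\ge\frac{d+1}{d}\,\alpha\Big(1-\sqrt{8\eu\,(\alpha/d!)^{1/d}}\Big)$ for all $d\ge1$ and $\alpha>0$.
\end{itemize}
\end{theorem}

Sparse minimal cochains have also been studied in bounded-degree complexes, by Kaufman, Kazhdan and Lubotzky~\cite{KKL} and by Evra and Kaufman~\cite{EK}. The aim there is a positive expansion constant rather than the optimal one.

Our proof uses local cuts, in the way Balogh, Clemen and Lidick\'y~\cite{BCL}, extending Erd\H{o}s, Faudree, Pach and Spencer~\cite{EFPS}, used them for making triangle-free graphs bipartite. One defines a cut from the adjacencies to a root, notes that it cannot beat the optimum, and averages over the root. The bound \eqref{eq:basic} is of this kind, and cuts defined by neighborhoods are also used in~\cite{KMS}. The new point is that we first choose an apex in every edge, and then use only those edges at the root whose apex is not the root. For graphs the apexes come from a maximum degree removal algorithm. For hypergraphs they come from a random walk on the edges. No computer calculation is needed.

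Part (c) is uniform in $d$, and this has a geometric application. Let $c_d$ be the largest constant such that, for every set of $n$ points in general position in $\mathbb R^d$, some point of $\mathbb R^d$ lies in at least $(c_d-o(1))\binom n{d+1}$ of the simplices they span. Boros and F\"uredi~\cite{BF} proved $c_2\ge2/9$, and B\'ar\'any~\cite{Barany} proved $c_d>0$. Bukh, Matou\v{s}ek and Nivasch~\cite{BMN} showed $c_d\le(d+1)!/(d+1)^{d+1}$. We will use the following result, in the form given in~\cite{MW}.

\begin{theorem}[Gromov~\cite{Gromov}]\label{thm:gromov}
For every $d\ge1$,
\[
c_d\ge\varphi_d\Big(\tfrac12\varphi_{d-1}\Big(\tfrac13\varphi_{d-2}\big(\cdots\tfrac1d\varphi_1\big(\tfrac1{d+1}\big)\cdots\big)\Big)\Big).
\]
\end{theorem}

Gromov deduced $c_d\ge\frac{2d}{(d+1)(d+1)!}$. The results of~\cite{KMS,MW} improve this by a bounded factor, and~\cite{KMS} gives $c_3>0.0748$. We gain a factor of order $d$.

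\begin{corollary}\label{cor:cd}
We have $c_d\ge\frac1{1000\,d!}$ for every $d$, and $c_3\ge\frac{3(2+\sqrt2)}{128}>0.08$.
\end{corollary}

In Section~\ref{sec:setup} we derive the inequality given by the local cuts. Section~\ref{sec:graphs} proves Theorem~\ref{thm:main}(a), Section~\ref{sec:low} proves (b) and (c), and Section~\ref{sec:points} proves Corollary~\ref{cor:cd}.

\section{Proof of Theorem~\ref{thm:main}}
The upper bounds in (a) and (b) follow from the construction above, so only the lower bounds need proof.

\subsection{Setup for local cuts}\label{sec:setup}
By \eqref{eq:min}, every subfamily of a minimal $d$-graph is minimal. We use this throughout.

Suppose that one vertex of every edge of $E$ has been chosen as its \emph{apex}. For a $(d+1)$-set $\sigma$, let $K(\sigma)$ be the number of vertices which are the apex of an odd number of the edges contained in $\sigma$.

\begin{lemma}\label{lem:cuts}
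For every minimal $d$-graph $E$ and every choice of apexes,
\[
d\,|\delta E|\ge(n-1)|E|-\sum_{\sigma\notin\delta E}K(\sigma).
\]
\end{lemma}

\begin{proof}
For a root $w\in V$ put
\[
S_w=\{\tau\setminus\{w\}: w\in\tau\in E,\ w\text{ is not the apex of }\tau\}.
\]
Give a $d$-set the sign $-1$ if it is an edge, and $+1$ otherwise. By \eqref{eq:min}, the signs of the members of $\delta S_w$ have a nonnegative sum. We add these sums over all $w$.

A $d$-set containing $w$ lies in $\delta S_w$ exactly when it is an edge whose apex is not $w$. These sets contribute $-(d-1)|E|$ in total.

Every other term belongs to a set $\sigma\setminus\{w\}$ with $|\sigma|=d+1$ and $w\in\sigma$. Fix $\sigma$. Let $I=\{w\in\sigma:\sigma\setminus\{w\}\in E\}$, so that $N=|I|$ is the number of edges in $\sigma$. Let $k_w$ be the number of these edges with apex $w$. The set $\sigma\setminus\{w\}$ contains $N-k_w$ members of $S_w$ if $w\notin I$, and $N-k_w-1$ members if $w\in I$. Hence $\sigma$ contributes
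\[
\big|\{w\in\sigma\setminus I: N-k_w\text{ odd}\}\big|-\big|\{w\in I: N-k_w\text{ even}\}\big|
=\big|\{w\in\sigma: N-k_w\text{ odd}\}\big|-N .
\]
If $N$ is even, this equals $K(\sigma)-N$. If $N$ is odd, it equals $d+1-K(\sigma)-N$, which is at most $d-N$ because some $k_w$ is odd. The numbers $N$ sum to $(n-d)|E|$ over all $\sigma$. Therefore
\[
0\le-(d-1)|E|+d\,|\delta E|+\sum_{\sigma\notin\delta E}K(\sigma)-(n-d)|E|.\qedhere
\]
\end{proof}

The simplest apexes come from an ordering of the vertices.

\begin{lemma}\label{lem:order}
Let $E$ be a minimal $d$-graph on the vertices $v_1,\dots,v_n$, and let $f_i$ be the number of edges with first vertex $v_i$. Then
\[
d\,|\delta E|\ge\sum_i f_i\,(n-2i+1).
\]
\end{lemma}

\begin{proof}
Let the apex of an edge be its first vertex. Let $\sigma\notin\delta E$ have first vertex $v$. All edges in $\sigma$ other than $\sigma\setminus\{v\}$ have apex $v$. Thus $K(\sigma)=2$ if $\sigma\setminus\{v\}\in E$, and $K(\sigma)=0$ otherwise. The first case occurs for at most $\sum_i(i-1)f_i$ sets $\sigma$. Now apply Lemma~\ref{lem:cuts}.
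\end{proof}

\subsection{Graphs}\label{sec:graphs}
For graphs we get an exact result for every $n$.

\begin{theorem}\label{thm:graphs}
Let $E$ be a minimal graph with $n$ vertices and $m$ edges, where $0<m\le n^2/9$. Define real numbers $0<a\le b$ by $a+2b=n$ and $ab=m$. Then
\[
|\delta E|\ge mb=\frac m4\Big(n+\sqrt{n^2-8m}\Big).
\]
If $m<n^2/9$, then equality holds only if $E$ is $K_{a,b}$ together with $b$ isolated vertices.
\end{theorem}

Theorem~\ref{thm:graphs} gives $\|\delta E\|\ge\frac34\beta(1+\sqrt{1-4\beta})$ whenever $\beta=\|E\|\le2/9$. This function of $\beta$ increases on $[0,2/9]$ to the value $2/9$, and for $\beta>2/9$ we have $\|\delta E\|>2/9$ by \eqref{eq:basic}. So Theorem~\ref{thm:main}(a) follows.

Call the members of $\delta E$ \emph{odd triples}. We need two simple estimates, valid in any graph with $n$ vertices, $m$ edges and maximum degree $\Delta$. First, every edge is the only edge in at least $n-2\Delta$ triples, so
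\begin{equation}\label{eq:sparse}
|\delta E|\ge m(n-2\Delta).
\end{equation}
Second, let $v$ have degree $f$. A triple $vxy$ is odd exactly when $xy$ lies in the symmetric difference of $E-v$ and the cut of $V\setminus\{v\}$ defined by $N(v)$. So the number of odd triples containing $v$ is at least
\begin{equation}\label{eq:vertex}
f(n-1-f)-(m-f),
\end{equation}
with equality only if every edge of $E-v$ has exactly one end in $N(v)$.

\begin{lemma}\label{lem:tail}
Let $a>0$. Every graph with $n$ vertices, $m$ edges and maximum degree at most $a$ has at least $m(n-a-m/a)$ odd triples.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $\Delta$ be the maximum degree. If $\Delta\le\sqrt m$, then \eqref{eq:sparse} suffices, as $2\sqrt m\le a+m/a$. Otherwise remove a vertex of degree $\Delta$. By \eqref{eq:vertex} and the induction hypothesis with $\Delta$ in place of $a$, the number of odd triples is at least
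\[
\Delta(n-1-\Delta)-(m-\Delta)+(m-\Delta)\Big(n-1-\Delta-\frac{m-\Delta}{\Delta}\Big)=m\Big(n-\Delta-\frac m\Delta\Big).
\]
Since $\sqrt m<\Delta\le a$, we have $\Delta+m/\Delta\le a+m/a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Repeatedly remove a vertex of maximum degree. Let $v_i$ be the $i$-th vertex removed and $f_i$ its degree at that time, so $f_1\ge f_2\ge\cdots$. Let $m_i=\sum_{l>i}f_l$ be the number of edges left after $i$ rounds, and let $s$ be the number of indices with $f_i>a$.

Fix $j\in\{0,\dots,s\}$. We count the odd triples according to their first vertex $v_i$.

\emph{Triples with $i\le j$.} Apply Lemma~\ref{lem:order} to the edges meeting $\{v_1,\dots,v_j\}$. All odd triples of this subgraph meet $\{v_1,\dots,v_j\}$, and each of the other $m_j$ edges lies in $j$ triples meeting this set. So $E$ has at least
\[
\sum_{i\le j}f_i\Big(\frac n2-i+\frac12\Big)-jm_j
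\]
odd triples of this kind.

\emph{Triples with $j<i\le s$.} By \eqref{eq:vertex}, there are at least $f_i(n-i-f_i)-m_i$ for each such $i$.

\emph{Triples with $i>s$.} By Lemma~\ref{lem:tail}, there are at least $m_s(n-s-a-m_s/a)$ in total.

We add these bounds and use $jm_j+\sum_{j<i\le s}m_i=\sum_{j<i\le s}(i-1)f_i+sm_s$. This gives $|\delta E|\ge B_j$, where
\[
B_j=\sum_{i\le j}f_i\Big(\frac n2-i+\frac12\Big)+\sum_{j<i\le s}f_i(n-2i+1-f_i)+m_s\Big(n-2s-a-\frac{m_s}a\Big).
\]
Put $\ell=s+m_s/a$. Define $f(x)=f_i$ on $(i-1,i]$ for $i\le s$, and $f(x)=a$ on $(s,\ell]$. Then $f$ is nonincreasing, $f\ge a$, $\int_0^\ell f=m$, and
\[
B_j=\int_0^jf(x)\Big(\frac n2-x\Big)dx+\int_j^\ell f(x)\big(n-2x-f(x)\big)dx .
\]

Next we average over $j$. Let
\[
\kappa(x)=1-\frac{a}{2f(x)-a},\qquad u(x)=2-\kappa(x)=\frac{2f(x)}{2f(x)-a}.
\]
The function $\kappa$ is nonincreasing, takes values in $[0,1)$, and vanishes on $(s,\ell]$. So we can choose $j\in\{0,\dots,s\}$ at random with $\Pr(j\ge x)=\kappa(x)$ for all $x\in(0,\ell]$. From $n=a+2b$ and $m=ab$ we get
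\[
(1-\kappa)f+\frac{\kappa n}2=a+b-\frac{m}{2f-a}=a+b-\frac{um}{2f}.
\]
Therefore
\[
\mathbb E B_j=\int_0^\ell f\cdot\Big(n-ux-(1-\kappa)f-\frac{\kappa n}2\Big)dx
=mb+\int_0^\ell u(x)\Big(\frac m2-xf(x)\Big)dx .
\]
Write $m=\int_0^\ell f(y)\,dy$ and $x=\int_0^xdy$ in the last integral. Then
\begin{align}
\mathbb E B_j-mb&=\frac12\iint_{0<y<x<\ell}\big(u(x)f(y)+u(y)f(x)-2u(x)f(x)\big)\,dy\,dx\notag\\
&=\frac12\iint_{0<y<x<\ell}u(x)\,\kappa(y)\,\big(f(y)-f(x)\big)\,dy\,dx\ \ge\ 0,\label{eq:double}
\end{align}
where we used the identity $f(x)\big(u(x)-u(y)\big)=u(x)\big(1-\kappa(y)\big)\big(f(y)-f(x)\big)$. This proves $|\delta E|\ge mb$.

Now suppose that $a<b$ and $|\delta E|=mb$. Then $s\ge1$, since otherwise \eqref{eq:sparse} gives $|\delta E|\ge m(n-2a)>mb$. So $\kappa>0$ on $(0,1]$, and equality in \eqref{eq:double} forces $f$ to be constant. In particular $m_s=0$. Both $j=0$ and $j=s$ have positive probability, so $B_0=B_s=mb$. As $B_s=m(n-s)/2$, we get $s=a$ and $f_1=\dots=f_a=b$.

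For $2\le i\le a$ the vertex $v_i$ is not adjacent to $v_1$, since its degree would then exceed the maximum degree $b$. Also, $|\delta E|=B_0$ forces equality in \eqref{eq:vertex} for $v_1$. Hence the $b$ later neighbors of $v_i$ lie in $N(v_1)$. So $E$ is the complete bipartite graph between $\{v_1,\dots,v_a\}$ and $N(v_1)$.
\end{proof}

\subsection{Low density range}\label{sec:low}
To apply Lemma~\ref{lem:cuts} to hypergraphs, we want edges in a common $(d+1)$-set to have the same apex most of the time. A \emph{star} is a nonempty family of edges with a common vertex. For $U\subseteq E$, let $\partial_EU$ be the family of $(d+1)$-sets which contain both an edge of $U$ and an edge of $E\setminus U$.

\begin{lemma}\label{lem:star}
Every nonempty $d$-graph $E$ contains a star $U$ with
\[
|\partial_EU|\le|U|\sqrt{2\eu\, n\,|E|^{1/d}}.
\]
\end{lemma}

The idea is to run a random walk on $E$ which exchanges one vertex at a time. If the walk leaves every star quickly, then its current edge consists of recently sampled vertices. But a short random list of vertices is unlikely to contain an edge of a sparse hypergraph.

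\begin{proof}
From an edge $\tau$, sample $w\in V$ uniformly. If $\tau\cup\{w\}$ contains edges other than $\tau$, move to one of them chosen uniformly. Otherwise stay at $\tau$. Let $P$ be the transition matrix. If $\tau\cup\tau'$ is a $(d+1)$-set containing $N$ edges, then $P(\tau,\tau')=1/(n(N-1))$. Thus $P$ is symmetric and the uniform distribution on $E$ is stationary.

For $U\subseteq E$ put $Q(U)=\sum_{\tau\in U,\,\tau'\in E\setminus U}P(\tau,\tau')$. A member of $\partial_EU$ with $N$ edges, $i$ of them in $U$, contributes $\frac{i(N-i)}{n(N-1)}\ge\frac1n$ to this sum. So $|\partial_EU|\le nQ(U)$. Let $h$ be the minimum of $Q(U)/|U|$ over all stars $U$. It suffices to prove
\begin{equation}\label{eq:h}
h^2\le 2\eu\,|E|^{1/d}/n,
\end{equation}
and we may assume $h>0$.

We start with the standard proof of Cheeger's inequality, see e.g.~\cite{LS}. For a vertex $v$ of positive degree, let $P_v$ be the principal submatrix of $P$ on the edges containing $v$. Its norm $\lambda$ is an eigenvalue with a nonnegative unit eigenvector $g$, which we extend by zero to $E$. For $t\ge0$, the set $\{g^2>t\}$ is empty or a star. Integrating over $t$ and applying the Cauchy--Schwarz inequality, we get
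\begin{align*}
h&\le\frac12\sum_{\tau,\tau'}P(\tau,\tau')\,|g(\tau)^2-g(\tau')^2|\\
&\le\Big(\frac12\sum_{\tau,\tau'}P(\tau,\tau')(g(\tau)-g(\tau'))^2\Big)^{1/2}
\Big(\frac12\sum_{\tau,\tau'}P(\tau,\tau')(g(\tau)+g(\tau'))^2\Big)^{1/2}
=\sqrt{1-\lambda^2}.
\end{align*}
Hence every $P_v$ has norm at most $1-1/L$, where $L=2/h^2$.

Let $\dots,\tau_{-2},\tau_{-1},\tau_0$ be the stationary walk, and let $w_k$ be the vertex sampled in the step from $\tau_{-k}$ to $\tau_{-k+1}$. The vertices $w_1,w_2,\dots$ are independent and uniform. The \emph{age} of $v\in\tau_0$ is the least $k\ge1$ with $v\notin\tau_{-k}$. Let $Y$ be the sum of the $d$ ages. Then
\[
\mathbb EY=\sum_{k\ge0}\sum_v\Pr\big(v\in\tau_0\cap\dots\cap\tau_{-k}\big)
=\sum_{k\ge0}\sum_v\frac{\mathbf 1^{T}P_v^k\mathbf 1}{|E|}
\le\sum_{k\ge0}\Big(1-\frac1L\Big)^k\sum_v\frac{\deg(v)}{|E|}=dL .
\]
In particular, the ages are almost surely finite. A vertex of age $k$ equals $w_k$. So the ages are distinct, and if they are $k_1<\dots<k_d$, then $\{w_{k_1},\dots,w_{k_d}\}\in E$. For fixed $k_1<\dots<k_d$, the latter event has probability $d!\,|E|/n^d$. By Jensen's inequality,
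\[
\eu^{-d}\le\mathbb E\,\eu^{-Y/L}
\le\frac{d!\,|E|}{n^d}\sum_{1\le k_1<\dots<k_d}\eu^{-(k_1+\dots+k_d)/L}
\le\frac{|E|}{n^d}\Big(\sum_{k\ge1}\eu^{-k/L}\Big)^d\le\frac{|E|L^d}{n^d}.
\]
Thus $1/L\le\eu|E|^{1/d}/n$, which is \eqref{eq:h}.
\end{proof}

As in the usual construction of expander decompositions, we now remove such stars one after another. This partitions any $d$-graph $E$ into stars $U_1,\dots,U_r$ such that the families $\partial_i=\partial_{U_i\cup\dots\cup U_r}U_i$ satisfy
\begin{equation}\label{eq:peel}
\sum_i|\partial_i|\le|E|\sqrt{2\eu\, n\,|E|^{1/d}} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $E$ be minimal and take this partition. Choose a common vertex of each $U_i$ as the apex of all its edges. Let $\sigma\notin\delta E$ contain edges from exactly $p$ of the stars. If $p\le1$, then $K(\sigma)=0$. If $p\ge2$, then $K(\sigma)\le p\le2(p-1)$, and $\sigma$ lies in exactly $p-1$ of the families $\partial_i$. Hence $\sum_{\sigma\notin\delta E}K(\sigma)\le2\sum_i|\partial_i|$. By Lemma~\ref{lem:cuts} and \eqref{eq:peel},
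\begin{equation}\label{eq:uniform}
d\,|\delta E|\ge|E|\Big(n-1-\sqrt{8\eu\, n\,|E|^{1/d}}\Big).
\end{equation}

Put $\eta(\beta)=\sqrt{8\eu(\beta/d!)^{1/d}}$ and $\psi(\beta)=\frac{d+1}d\beta(1-\eta(\beta))$. If $\beta=\|E\|$, then $|E|\le\beta n^d/d!$. So \eqref{eq:basic} and \eqref{eq:uniform} give $\|\delta E\|\ge\max\{\beta,\psi(\beta)\}-o(1)$ as $n\to\infty$, uniformly in $\beta$. Wherever $\psi(\beta)\ge\beta>0$ we have $\eta(\beta)\le\frac1{d+1}$, and thus
\[
\psi'(\beta)=\frac{d+1}{d}\Big(1-\Big(1+\frac1{2d}\Big)\eta(\beta)\Big)>0 .
\]
So $\max\{\beta,\psi(\beta)\}$ is nondecreasing, and $\varphi_d(\alpha)\ge\psi(\alpha)$.
\end{proof}

For the sharp order of the error term we treat the vertices of large degree separately, as Matou\v{s}ek and Wagner~\cite{MW} did for $d=3$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We may assume $d\ge2$. Let $\varepsilon>0$ be small and $n$ large in terms of $d$. Let $E$ be minimal with density $\beta$, and let $A$ be the set of vertices of degree at least $\varepsilon n^{d-1}$. Then $|A|\le d|E|/(\varepsilon n^{d-1})\le\beta n/\varepsilon$. Let $E_1$ consist of the edges meeting $A$, and let $E_0=E\setminus E_1$. Lemma~\ref{lem:order}, with the vertices of $A$ first, gives
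\[
d\,|\delta E_1|\ge(n-2|A|)|E_1| .
\]

Partition $E_0$ into stars $U_i$ as in \eqref{eq:peel}. If $v$ is a common vertex of $U_i$, then $\lk_vU_i$ is a $(d-1)$-graph on $V\setminus\{v\}$ with fewer than $\varepsilon n^{d-1}$ edges. Adding $v$ to every member of a family on $V\setminus\{v\}$ commutes with taking the coboundary. So $\lk_vU_i$ is minimal, and its coboundary in $V\setminus\{v\}$ has size $|\delta U_i|$. By \eqref{eq:uniform} for $(d-1)$-graphs,
\[
(d-1)|\delta U_i|\ge|U_i|\Big(n-2-n\sqrt{8\eu\,\varepsilon^{1/(d-1)}}\Big).
\]
The common members of $\delta U_i$ and $\delta(U_{i+1}\cup\dots\cup U_r)$ lie in $\partial_i$, and $|E_0|\le\varepsilon n^d$. Therefore
\[
|\delta E_0|\ge\sum_i|\delta U_i|-2\sum_i|\partial_i|
\ge|E_0|\Bigg(\frac{n-2-n\sqrt{8\eu\,\varepsilon^{1/(d-1)}}}{d-1}-n\sqrt{8\eu\,\varepsilon^{1/d}}\Bigg)\ge\frac{n|E_0|}{d},
\]
by the choice of $\varepsilon$ and $n$.

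A member of $\delta E_0\cap\delta E_1$ consists of an edge of $E_0$ and a vertex of $A$. Hence
\[
|\delta E|\ge|\delta E_0|+|\delta E_1|-2|A||E_0|\ge|E|\Big(\frac nd-2|A|\Big).
\]
Together with \eqref{eq:basic}, this gives
\[
\|\delta E\|\ge\max\Big\{\beta,\ \frac{d+1}{d}\beta\Big(1-\frac{2d\beta}{\varepsilon}\Big)\Big\}.
\]
As in the previous proof, the right side is nondecreasing in $\beta$. So $\varphi_d(\alpha)\ge\frac{d+1}d\alpha-O_d(\alpha^2)$.
\end{proof}

\subsection{Heavily covered points}\label{sec:points}

\begin{proof}[Proof of Corollary~\ref{cor:cd}]
We have $\frac13\varphi_1(\frac14)=\frac18$. So Theorem~\ref{thm:gromov}, \eqref{eq:basic} and Theorem~\ref{thm:main}(a) give $c_3\ge\frac12\varphi_2(\frac18)=\frac{3(2+\sqrt2)}{128}$.

Now let $D=d+1$. Theorem~\ref{thm:gromov} and \eqref{eq:basic} give $c_d\ge1/D!$, so we may assume $D\ge1000$. Put $M=\lfloor D/70\rfloor$ and $\eta_k=\sqrt{70/(kD)}$. Let $\gamma_k=\frac{k+1}k(1-\eta_k)$ for $k\le M$, and $\gamma_k=1$ for $k>M$. Define
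\[
\alpha_1=\frac1D,\qquad\alpha_{k+1}=\frac{\gamma_k\alpha_k}{D-k}\quad(1\le k\le d).
\]
For $k\le M$ we have $\alpha_k\le k\big(\frac{70}{69D}\big)^k$. Since $k!\ge\eu(k/\eu)^k$ and $(k/\eu)^{1/k}\le\eu^{1/\eu^2}<1.15$, it follows that
\[
8\eu\Big(\frac{\alpha_k}{k!}\Big)^{1/k}\le8\eu\cdot\frac{1.15\,\eu}{k}\cdot\frac{70}{69D}<\eta_k^2 .
\]
So Theorem~\ref{thm:main}(c) gives $\varphi_k(\alpha_k)\ge\gamma_k\alpha_k$ for $k\le M$. For $k>M$ the same holds by \eqref{eq:basic}. The profiles are nondecreasing, so Theorem~\ref{thm:gromov} yields
\[
c_d\ge\alpha_{d+1}=\frac{M+1}{D!}\prod_{k\le M}(1-\eta_k).
\]
Here $\eta_k<0.27$, so $1-\eta_k\ge\eu^{-1.2\eta_k}$. Also $\sum_{k\le M}\eta_k\le2\sqrt{70M/D}\le2$. Therefore
\[
c_d\ge\frac{D}{70\,\eu^{2.4}\,D!}>\frac1{1000\,d!}.\qedhere
\]
\end{proof}

\subsection{Concluding Remarks}
The construction of Matou\v{s}ek and Wagner gives $\varphi_k(\alpha)\le\frac{k+1}k\alpha$ for $\alpha\le k!/(k+1)^k$. Consequently, for large $d$ the right side in Theorem~\ref{thm:gromov} is at most $1/d!$. So Corollary~\ref{cor:cd} is, up to the constant, the best bound that this theorem can give. We did not try to optimize the constant. The gap to the upper bound of~\cite{BMN} remains large.

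We have not proved the exact formula of Conjecture~\ref{conj:main} for $d\ge3$. Theorem~\ref{thm:main}(b) gives its main term and the order of its second term. By Lemma~\ref{lem:cuts}, it would suffice to show that every $d$-graph violating the formula has a choice of apexes with $\sum_{\sigma\notin\delta E}K(\sigma)\le(\xi+o(1))n|E|$.

\begin{thebibliography}{99}

\bibitem{BCL} J.~Balogh, F.~C. Clemen, and B.~Lidick\'y. Max cuts in triangle-free graphs. In \emph{Extended Abstracts EuroComb 2021}. Birkh\"auser, 2021.

\bibitem{Barany} I.~B\'ar\'any. A generalization of Carath\'eodory's theorem. \emph{Discrete Math.}, 40:141--152, 1982.

\bibitem{BF} E.~Boros and Z.~F\"uredi. The number of triangles covering the center of an $n$-set. \emph{Geom. Dedicata}, 17:69--77, 1984.

\bibitem{BMN} B.~Bukh, J.~Matou\v{s}ek, and G.~Nivasch. Stabbing simplices by points and flats. \emph{Discrete Comput. Geom.}, 43:321--338, 2010.

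\bibitem{EFPS} P.~Erd\H{o}s, R.~Faudree, J.~Pach, and J.~Spencer. How to make a graph bipartite. \emph{J. Combin. Theory Ser. B}, 45:86--98, 1988.

\bibitem{EK} S.~Evra and T.~Kaufman. Bounded degree cosystolic expanders of every dimension. In \emph{Proc. 48th ACM Symposium on Theory of Computing}, pages 36--48, 2016.

\bibitem{Gromov} M.~Gromov. Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry. \emph{Geom. Funct. Anal.}, 20:416--526, 2010.

\bibitem{KKL} T.~Kaufman, D.~Kazhdan, and A.~Lubotzky. Isoperimetric inequalities for Ramanujan complexes and topological expanders. \emph{Geom. Funct. Anal.}, 26:250--287, 2016.

\bibitem{KMS} D.~Kr\'al', L.~Mach, and J.-S. Sereni. A new lower bound based on Gromov's method of selecting heavily covered points. \emph{Discrete Comput. Geom.}, 48:487--498, 2012.

\bibitem{LS} G.~F. Lawler and A.~D. Sokal. Bounds on the $L^2$ spectrum for Markov chains and Markov processes: a generalization of Cheeger's inequality. \emph{Trans. Amer. Math. Soc.}, 309:557--580, 1988.

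\bibitem{LM} N.~Linial and R.~Meshulam. Homological connectivity of random 2-complexes. \emph{Combinatorica}, 26:475--487, 2006.

\bibitem{MW} J.~Matou\v{s}ek and U.~Wagner. On Gromov's method of selecting heavily covered points. \emph{Discrete Comput. Geom.}, 52:1--33, 2014.

\bibitem{MeWa} R.~Meshulam and N.~Wallach. Homological connectivity of random $k$-dimensional complexes. \emph{Random Structures Algorithms}, 34:408--417, 2009.

\end{thebibliography}

\end{document}
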